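\documentclass[10pt,a4paper]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newenvironment{proof}[1][Proof]{\noindent \textit{#1.} }{\hfill $\Box$\medskip}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}

\title{The exact critical point of long-range directed polymers and of
branching processes in a space-time random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

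\begin{document}

\maketitle

\begin{abstract}
\noindent Let $(Z_n)$ be the population size of a branching random walk on
$\Z^d$, $d\in\{1,2\}$, in an i.i.d.\ space-time environment $\zeta$, with jumps
of tail index $\alpha<d$. The martingale $W_n=\E(Z_n|\zeta)/\E Z_n$ is the
partition function of a directed polymer. For $\alpha$ close to $d$, we show that
its limit is non-degenerate if and only if $(W_n)$ is bounded in $L^2$, and that
the same explicit condition governs the weighted moments of the limit up to any
prescribed order. At the critical point, $W_n$ decays polynomially, and the
point-to-point partition functions converge to a universal, scale invariant,
non-Gaussian limit. The free energy vanishes with exponent $\alpha/(d-\alpha)$.
These results disprove a conjecture of Junk and Lacoin, and establish for this
model the behaviour predicted in physics slightly above the critical dimension.
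\end{abstract}

\section{Introduction and main results}

For a supercritical branching process in an environment which is i.i.d.\ in time,
the limit of the normalized population size is well understood. Explicit
necessary and sufficient conditions are known for its non-degeneration (Tanny
\cite{Tanny}), for its moments (Guivarc'h and Liu \cite{GL}) and for its weighted
moments (Liang and Liu \cite{LL}). Much less is known when the individuals move
and the environment also varies in space. The quenched mean of the population is
then the partition function of a directed polymer, and a criterion for
non-degeneration amounts to a formula for the critical point of that model. In
this paper we obtain such a formula for a family of transient walks, and we
describe the behaviour below, at and just above the critical point.

Let $d\in\{1,2\}$ and $0<\alpha<d$, and put
\[
\eps=d/\alpha-1>0.
\]
Let $(S_n)$ be a symmetric random walk on $\Z^d$, with law $\bP$, step
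distribution $\nu$ and transition probabilities $p_n(x)=\bP(S_n=x)$. Write
$r(n)=\sum_xp_n(x)^2$ and $R=\sum_{n\ge1}r(n)$. The notation $f\asymp g$ means that
$f/g$ is bounded away from $0$ and $\infty$. We assume that
\begin{equation}\label{H1}
\nu(x)\asymp|x|^{-d-\alpha}\qquad(|x|\to\infty),
\end{equation}
and that, for a constant $\Lambda\ge1$,
\begin{equation}\label{H2}
\Lambda^{-1}n^{-1-\eps}\le r(n)\le\max_xp_n(x)\le q(n):=\Lambda n^{-1-\eps}
\qquad(n\ge1).
\end{equation}
The basic examples are
\begin{equation}\label{ex}
\begin{aligned}
d=1:&\quad \nu(x)=c_\alpha|x|^{-1-\alpha}\one_{\{x\ne0\}};\\
d=2:&\quad \hat\nu(\theta)=1-\Big(\tfrac12\sin^2\tfrac{\theta_1}2
+\tfrac12\sin^2\tfrac{\theta_2}2\Big)^{\alpha/2},
\end{aligned}
\end{equation}
where $\hat\nu$ is the characteristic function. (In the second example, one step
consists of a random number of lazy nearest-neighbour steps, with generating
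function $1-(1-s)^{\alpha/2}$.) In both cases
$1-|\hat\nu(\theta)|\asymp|\theta|^\alpha$ on $[-\pi,\pi]^d$, uniformly in
$\alpha\in[d/2,d)$. By Fourier inversion, (\ref{H2}) then holds with a constant
$\Lambda$ which does not depend on $\alpha$.

Let $\omega(n,x)$, $n\ge1$, $x\in\Z^d$, be i.i.d.\ non-constant random variables
with $\lambda(\beta)=\ln\E e^{\beta\omega}<\infty$ for all real $\beta$. For
$\beta>0$, set
\[
\eta(n,x)=e^{\beta\omega(n,x)-\lambda(\beta)},\qquad
\sigma^2=\Var\,\eta=e^{\lambda(2\beta)-2\lambda(\beta)}-1 .
\]
Let $\zeta=(\zeta(n,x))$ be i.i.d.\ random offspring laws, where $\zeta(n,x)$ has
mean $m\,\eta(n,x)$ for a constant $m>0$. The branching process starts with one
individual at the origin. At time $n$, each individual makes a step with law
$\nu$; if it arrives at $x$, it is replaced there by a number of children with law
$\zeta(n,x)$. Given $\zeta$, all these choices are independent (see Yoshida
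\cite{Yo}). If $Z_n$ is the size of generation $n$, then $\E Z_n=m^n$ and
\begin{equation}
W_n:=\frac{\E(Z_n|\zeta)}{\E Z_n}=\bE\prod_{i=1}^n\eta(i,S_i).
\end{equation}
This is a nonnegative martingale. We write $W=\lim_nW_n$ and $W^*=\sup_nW_n$.

There is a critical point $\beta_c$ such that $W>0$ a.s.\ for $\beta<\beta_c$ and
$W=0$ a.s.\ for $\beta>\beta_c$ \cite{CY,Co}. The martingale is bounded in $L^2$ if
and only if $\sigma^2R<1$ (cf.\ \cite{Bo,Co}). Hence $\beta_c\ge\beta_2$, where
$\beta_2$ is the root of
\begin{equation}\label{beta2}
e^{\lambda(2\beta_2)-2\lambda(\beta_2)}=1+1/R .
\end{equation}
The moment exponent and the free energy are defined by
\[
p^*(\beta)=\sup\{p\ge1:\sup_n\E W_n^p<\infty\},\qquad
\mathsf f(\beta)=\lim_{n\to\infty}\frac1n\ln W_n ,
\]
where the limit exists a.s.\ and is not random \cite{Co}.

For the simple random walk in dimension $d\ge3$, the value of $\beta_c$ is unknown.
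When it is finite, one knows that $\beta_c>\beta_2$ \cite{BGH,BS,BT}, that $W>0$ at
$\beta_c$ with $p^*(\beta_c)=1+2/d$ \cite{JL1,JL3,J2}, and that $\mathsf f$ vanishes
at $\beta_c$ faster than any power \cite{La2}. For walks of tail index $\alpha$,
Junk and Lacoin \cite[Section 2.7]{JL2} proved that $W>0$ implies
$p^*(\beta)\ge1+\alpha/d$, and deduced that $\beta_c=\beta_2$ in the borderline
case $\alpha=d$. They conjectured that, for regular tails,
\begin{equation}\label{conj}
\lim_{\beta\uparrow\beta_c}p^*(\beta)=p^*(\beta_c)=1+\alpha/d .
\end{equation}
For every $\alpha<d$ this would give $\beta_c>\beta_2$, and $W>0$ at $\beta_c$. We
shall see that for $\alpha$ close to $d$ the transition is of another kind.

\emph{Fix $\Lambda$, the law of $\omega$, and an integer $k\ge8$. All the results
below hold under (\ref{H1}) and (\ref{H2}) for $\eps\le\eps_0$, where $\eps_0>0$
depends only on these three data.} In the examples (\ref{ex}), they therefore hold
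for all $\alpha$ in an interval $(\alpha_0,d)$.

We begin with non-degeneration and moments.

\begin{theorem}\label{thm1}
Let $1\le p<k$, and let $\ell:[0,\infty)\to(0,\infty)$ be locally bounded and
slowly varying at $\infty$. For every $\beta>0$, the following are equivalent:
\begin{itemize}
\item[\rm(a)] $\sigma^2R<1$;
\item[\rm(b)] $\P(W>0)>0$;
\item[\rm(c)] $\E W^*<\infty$;
\item[\rm(d)] $0<\E W^p\ell(W)<\infty$;
\item[\rm(e)] $\E W^{*k}<\infty$.
\end{itemize}
In particular $\beta_c=\beta_2\in(0,\infty)$, and $W=0$ a.s.\ at $\beta_c$.
\end{theorem}

Thus $p^*(\beta)\ge k$ for all $\beta<\beta_c$, while $p^*(\beta_c)=1$. Both
equalities in (\ref{conj}) fail. The equivalence of (b) and (c) for directed
polymers is due to Junk \cite{J1}; what is new is that they are equivalent to (a)
and to (e). The criterion passes to the population itself.

\begin{corollary}\label{cor1}
If $m>1$ and $\E Z_1^k<\infty$, then the equivalences of Theorem \ref{thm1} remain
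true with $W$ and $W^*$ replaced by $\lim_nZ_n/m^n$ and $\sup_nZ_n/m^n$.
\end{corollary}

We next consider the rate at which $W_n$ tends to $0$.

\begin{theorem}\label{thm2}
At $\beta=\beta_c$, there are constants $0<c<C<\infty$ such that almost surely
\[
n^{-C}\le W_n\le n^{-c}\qquad\text{for all large }n .
\]
\end{theorem}

\begin{theorem}\label{thm3}
As $\beta\downarrow\beta_c$,
\[
-\mathsf f(\beta)\asymp(\beta-\beta_c)^{\alpha/(d-\alpha)} .
\]
\end{theorem}

By (\ref{H2}), the walk has spectral dimension $D=2+2\eps$. For $D$ slightly
larger than $2$, renormalization arguments for the KPZ equation predict a
transition governed by a non-trivial fixed point, with the space-time scaling of
the free walk and a correlation time of order $|\beta-\beta_c|^{-2/(D-2)}$ (Doty
and Kosterlitz \cite{DK}, L\"assig \cite{Las}). Since
$2/(D-2)=\alpha/(d-\alpha)$, Theorem \ref{thm3} confirms this exponent. Our last
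result constructs the fixed point.

For integers $0\le a\le b$, let
\[
W_{a,b}(x,y)=\bE\Big(\prod_{i=a+1}^b\eta(i,S_i)\,\one_{\{S_b=y\}}\,\Big|\,S_a=x\Big),
\]
the walk being started from $x$ at time $a$. For real $N\ge1$ and $0\le s<t$, let
$\cW^N_{s,t}$ be the random measure on $\R^d\times\R^d$ with density
\[
\cW^N_{s,t}(x,y)=N^{d/\alpha}\,W_{\lfloor Ns\rfloor,\lfloor Nt\rfloor}
\big(\lfloor N^{1/\alpha}x\rfloor,\lfloor N^{1/\alpha}y\rfloor\big).
\]

\begin{theorem}\label{thm4}
Assume in addition that $|\hat\nu(\theta)|<1$ for $\theta\notin2\pi\Z^d$, and that
$n^{-1/\alpha}S_n$ converges in law, as is the case in (\ref{ex}). Let $(Q_t)$ be
the semigroup of the limiting stable process. At $\beta=\beta_c$, as $N\to\infty$,
the family $(\cW^N_{s,t})_{s<t}$ converges in finite-dimensional distributions,
for the vague topology, to a family of random measures $(\cW_{s,t})_{s<t}$.
Moreover:
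\begin{itemize}
\item[\rm(i)] the law of the limit depends only on $(Q_t)$, and not otherwise on
$\nu$ or on the law of $\omega$;
\item[\rm(ii)] for each $a>0$, the family
$\big(a^{-d/\alpha}\cW_{as,at}(a^{1/\alpha}\,\cdot\,)\big)_{s<t}$ has the same law as
$(\cW_{s,t})_{s<t}$;
\item[\rm(iii)] $\cW_{s,t}$ has mean $dx\,Q_{t-s}(x,dy)$ and is not deterministic.
Being nonnegative, it is not Gaussian.
\end{itemize}
\end{theorem}

The limit is an analogue, above the critical dimension, of the critical
two-dimensional stochastic heat flow of Caravenna, Sun and Zygouras \cite{CSZ2}.
That flow arises when $\beta\to0$ with $N$, and a change of scale changes its
parameter. Here $\beta$ is fixed and the limit is exactly scale invariant.

We do not determine the best value of $\eps_0$. The simple random walk on $\Z^3$,
which satisfies (\ref{H2}) with $\eps=1/2$ and has $\beta_c>\beta_2$, indicates that
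some restriction is needed.

The proofs rest on the following observation. At $\beta_2$, the interaction of two
replicas has the same strength at every scale, and this strength is small with
$\eps$. The expansion of the $k$th moment in successive pair interactions is then
dominated by the powers of a small multiple of Hilbert's kernel $1/(v+v')$, so it
converges uniformly over all scales. Several of our tools come from the planar
theory. The decomposition into stretches of collisions is that of \cite{CSZ1,CZ},
and the use of a large Laplace parameter is as in \cite{GQT}. The upper bound on
$\mathsf f$ uses coarse graining and a change of measure as in \cite{La1,BCT}; for
the planar counterpart of Theorem \ref{thm3}, see \cite{BCT,BN}. A Lindeberg
argument for uniqueness of the limit appears in \cite{CSZ2}, and the idea of
exchanging whole time slices is Tsai's \cite{Ts}.

\vskip2mm
Section 2 contains the moment inequalities on which everything depends. In
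Section 3 we deduce the decay of fractional moments at $\beta_2$. Theorem
\ref{thm1} and Corollary \ref{cor1} are proved in Section 4, Theorems \ref{thm2}
and \ref{thm3} in Section 5, and Theorem \ref{thm4} in Section 6.

\section{Key inequalities}

We write $P$ for the transition operator of the walk and, for a probability $\mu$
on $\Z^d$, $W_n(\mu)=\sum_{x,y}\mu(x)W_{0,n}(x,y)$. We always take $\eps\le1/20$.
Unless otherwise stated, the constants $c,C>0$ may depend on $\nu$, $\Lambda$, $k$ and
the law of $\omega$, but not on the time scale, nor on $\beta$ in a right
neighbourhood of $\beta_2$. By (\ref{H1}), truncation of the steps at $t$ and
Kolmogorov's inequality give
\begin{equation}\label{tail}
\bP\Big(\max_{i\le n}|S_i|>t\Big)\le Cnt^{-\alpha}\quad(t>0),
\qquad\text{whence}\qquad \bE|S_n|^{\alpha/2}\le C\sqrt n .
\end{equation}

We first deal with second moments. A \emph{chain} is a sequence of integers
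$n_0<\dots<n_j$, $j\ge0$. Its weight is
$\sigma^{2j+2}\prod_{i=1}^jr(n_i-n_{i-1})$. Let $T(u)$ be the total weight of the
chains from $0$ to $u$, so that $T(0)=\sigma^2$, and let $U(t)=\sum_{0\le u\le t}T(u)$.
Define $T(u,z)$ in the same way, replacing the product of the $r(n_i-n_{i-1})$ by
the convolution of the functions $p_{n_i-n_{i-1}}^2$, evaluated at $z$. Thus
$\sum_zT(u,z)=T(u)$. Expanding $W_{0,n}$ in the orthogonal products of the
variables $\eta-1$, we get
\begin{multline}\label{cov}
\Cov\big(\langle f,W_{0,n}g\rangle,\langle \tilde f,W_{0,n}\tilde g\rangle\big)\\
=\sum_{1\le a\le b\le n}\sum_{x,z}(P^af\cdot P^a\tilde f)(x)\,T(b-a,z)\,
(P^{n-b}g\cdot P^{n-b}\tilde g)(x+z).
\end{multline}
In particular,
\begin{equation}\label{var}
\Cov\big(W_n(\mu),W_n(\tilde\mu)\big)
=\sum_{a=1}^n\langle P^a\mu,P^a\tilde\mu\rangle\,U(n-a).
\end{equation}

Put $\hat r(s)=\sum_{n\ge1}r(n)e^{-sn}$. Let $F=0$ if $\beta\le\beta_2$, and let $F>0$
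be the root of $\sigma^2\hat r(F)=1$ if $\beta>\beta_2$. In the latter case
$R-\sigma^{-2}=\sum_nr(n)(1-e^{-Fn})\asymp F^\eps$ for $F\le1$. Since $\sigma^2$ has a
positive derivative in $\beta>0$,
\begin{equation}\label{F}
F\asymp(\beta-\beta_2)^{1/\eps}\qquad(\beta\downarrow\beta_2).
\end{equation}

\begin{lemma}\label{lem1}
{\rm(i)} If $9\le A\le2^{1/\eps}$ and $AF\le1$, then for all $t\ge1$,
\[
\sum_{u\le t}T(u)e^{-AFu}\le\frac{80\Lambda}{\ln A}\,t^\eps .
\]
{\rm(ii)} If $\beta\ge\beta_2$, then $U(t)\ge ct^\eps$ for all integers $t\ge1$. If
moreover $e^{Ft}\ge2\Lambda^2$, then $U(3t)\ge ce^{Ft}t^\eps$.
\end{lemma}

\begin{proof}
(i) Let $s=AF+1/t\le2$. The sum is at most
\[
e\sum_uT(u)e^{-su}=\frac e{\sigma^{-2}-\hat r(s)}\le\frac e{\hat r(F)-\hat r(s)} .
\]
For $1/s\le n\le A/s$ we have $Fn\le1$ and $(s-F)n\ge1/2$, so that
$e^{-Fn}-e^{-sn}\ge1/7$. Also $n^{-\eps}\ge s^\eps/2\ge t^{-\eps}/2$. The sum of $1/n$
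over this range is at least $\ln(A/3)\ge\frac12\ln A$. Hence
$\hat r(F)-\hat r(s)\ge t^{-\eps}\ln A/(28\Lambda)$.

(ii) The sequence $\sigma^{-2}T(u)e^{-Fu}$ is the mass function of the renewal
process whose inter-arrival time $\tau$ has law $\sigma^2r(n)e^{-Fn}$. We have
$\bE(\tau\wedge t)\le C\sigma^2t^{1-\eps}$. By Wald's identity, the expected number of
renewals in $[0,t]$ is at least $t/\bE(\tau\wedge t)$. Thus
\begin{equation}\label{wald}
\sum_{u\le t}T(u)e^{-Fu}\ge ct^\eps .
\end{equation}
As $r(n+t)\le\Lambda^2r(n)$, we have $\bP(\tau>a+t)\le\Lambda^2e^{-Ft}\bP(\tau>a)$ for
all integers $a\ge0$. Decomposing at the last renewal in $[0,t]$, we see that
$(t,2t]$ contains a renewal with probability at least $1-\Lambda^2e^{-Ft}\ge1/2$.
Applying (\ref{wald}) from the first such renewal gives
$\sum_{t<u\le3t}T(u)e^{-Fu}\ge ct^\eps/2$.
\end{proof}

We now turn to higher moments. For $\mathbf x\in(\Z^d)^k$, define $V(\mathbf x)\ge0$ by
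$1+V(\mathbf x)=\E\prod_i\eta(1,x_i)$. If $\mathbf S=(S^1,\dots,S^k)$ consists of
independent walks started from $\mathbf x$, then
\begin{equation}\label{replica}
\E\prod_{i=1}^kW_N(\delta_{x_i})=\bE_{\mathbf x}\prod_{n=1}^N(1+V(\mathbf S_n)).
\end{equation}
Join two walkers by an edge if they meet at some time in $[1,N]$, and let
$\mathcal C_N$ be the event that the resulting graph is connected. Put
\[
\kappa_k(N)=\sum_{\mathbf x:\,x_1=0}\bE_{\mathbf x}
\Big(\one_{\mathcal C_N}\prod_{n=1}^N(1+V(\mathbf S_n))\Big).
\]

\begin{theorem}\label{key}
Let $k\ge2$, $\gamma=1/10$ and $w=\E\eta^k-1$. There are $A\ge9$ and
$\eps_1\in(0,1)$, depending only on $k$ and $\Lambda$, such that the following hold
whenever $\eps\le\eps_1$, $w\le\eps_1$ and $AF\le1$.
\begin{itemize}
\item[\rm(i)] For every probability $\mu$ and all integers $1\le l\le N$,
\[
\E W_N(P^l\mu)^k\le Ce^{AFN}(N/l)^{\eps+\gamma}.
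\]
\item[\rm(ii)] If $\beta<\beta_2$, then $\sup_N\E W_N^k<\infty$.
\item[\rm(iii)] If $\beta\ge\beta_2$, then
$\kappa_k(N)\le Ce^{AFN}N^{(k-1)(1+\eps)}$.
\end{itemize}
\end{theorem}

\begin{proof}
A \emph{label} is a partition $\pi$ of $\{1,\dots,k\}$ whose blocks are not all
singletons. It is \emph{simple} if it consists of one pair and of singletons, and
\emph{multiple} otherwise. Let $b$ be the number of labels. Let $D_\pi$ be the set
of configurations which are constant on each block of $\pi$. Put $w_\pi=\sigma^2$ for
simple labels and $w_\pi=w$ for multiple ones. By H\"older's inequality $V\le w$, so
$V\le\sum_\pi w_\pi\one_{D_\pi}$.

Insert this bound in (\ref{replica}) and expand the product. Apart from the term
$1$, we obtain a sum over \emph{diagrams}, that is, finite sets of marked times,
each carrying a label. Cut each diagram into \emph{stretches}. A stretch is either
a single mark with a multiple label, or a maximal run of successive marks with the
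same simple label. Let the $i$th stretch begin at time $t_i$ and end at time $s_i$,
and put
\[
u_i=s_i-t_i\ge0,\qquad v_i=t_i-s_{i-1}\ge1,\qquad s_0=0 .
\]
We let the walkers start from $\mu$ at time $-l$, where $l=0$ is allowed for the
moment. Set $y_1=l+v_1$ and, for $i\ge2$,
\[
y_i=\begin{cases}v_{i-1}+u_{i-1}+v_i&\text{if stretch $i-1$ is simple},\\
v_i&\text{if stretch $i-1$ is multiple}.\end{cases}
\]
We claim that, given the constraints of the earlier stretches and after summation
over its interior marks, stretch $i$ contributes a factor at most
\begin{equation}\label{factor}
q(y_i)\,T(u_i)\quad\text{if it is simple},\qquad
q(y_i)\,w\,q(v_i)\quad\text{if it is multiple}.
\end{equation}

Indeed, suppose that stretch $i-1$ is simple. Its label differs from that of
stretch $i$, so some walker $j$ is constrained at time $t_i$ but not during stretch
$i-1$. The $y_i$ increments of this walker over $(s_{i-2},t_i]$ appear in no earlier
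constraint. Given the starting points and all the other increments, walker $j$ is
at the required place at time $t_i$ with probability at most $q(y_i)$. If $i=1$, or
if stretch $i-1$ is multiple, the same holds for any walker $j$ constrained at time
$t_i$, using its last $y_i$ increments. If stretch $i$ is simple, its remaining
constraints say that two walkers have equal displacements between successive
marks. They are independent of the past, and summing over the marks gives
$T(u_i)$. If stretch $i$ is multiple, its label also imposes a coincidence not
involving $j$, which has conditional probability at most $q(v_i)$. This proves
(\ref{factor}).

Write $T_A(u)=T(u)e^{-AFu}$ and
\begin{align*}
\cK(v,v')&=b\sum_{u\ge0}T_A(u)\,q(v+u+v')+b\,w\,q(v)q(v'),\\
h(v)&=b\sum_{u\le N}T_A(u)+b\,w\,q(v).
\end{align*}
Regard $\cK$ as a matrix indexed by $\{1,\dots,N\}$, and let $H=\sum_{j\ge0}\cK^jh$.
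Since $\sum_iu_i\le N$, (\ref{factor}) gives
\begin{equation}\label{sum}
\E W_N(P^l\mu)^k\le1+e^{AFN}\sum_{v\le N}q(l+v)H(v).
\end{equation}

Let $\delta=80\Lambda/\ln A$. Split the sum over $u$ into the ranges $u\le t$ and
$2^{i-1}t<u\le2^it$, $i\ge1$. Lemma \ref{lem1}(i) then gives
$\sum_uT_A(u)q(t+u)\le5\Lambda\delta/t$. Also $q(v)q(v')\le2\Lambda^2/(v+v')$. Thus
\[
\cK(v,v')\le\frac{b(5\Lambda\delta+2\Lambda^2w)}{v+v'},
\qquad\text{while}\qquad
\sum_{v'\ge1}\frac{(v')^{-\gamma}}{v+v'}\le\frac{\pi}{\sin\pi\gamma}\,v^{-\gamma}.
\]
We choose $A$ large, and then $\eps_1$ small with $A\le2^{1/\eps_1}$, so that
\begin{equation}\label{schur}
\sum_{v'\ge1}\cK(v,v')(v')^{-\gamma}\le\tfrac14v^{-\gamma}\qquad(v\ge1).
\end{equation}
These choices depend only on $k$ and $\Lambda$.

(i) For $v\le N$ we have $h(v)\le CN^\eps\le CN^{\eps+\gamma}v^{-\gamma}$. By
(\ref{schur}),
\begin{equation}\label{Hbound}
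H(v)\le CN^{\eps+\gamma}v^{-\gamma}.
\end{equation}
As $\sum_vq(l+v)v^{-\gamma}\le Cl^{-\eps-\gamma}$, the assertion follows from
(\ref{sum}).

(ii) Now $F=0$ and $U(\infty)=\sigma^2/(1-\sigma^2R)<\infty$. So $h$ is bounded
uniformly in $N$, and $\cK(v,v')\le b(U(\infty)+w\Lambda)q(v')$. Choose $L$, depending
on $\beta$, such that $\sum_{v'>L}\cK(v,v')\le1/4$ for all $v$. By (\ref{schur}), the
function $\phi(v)=\max(1,(L/v)^\gamma)$ satisfies $\cK\phi\le\phi/2$. Hence $H$ is
bounded uniformly in $N$, and we apply (\ref{sum}) with $l=0$.

(iii) Call a diagram connected if the blocks of its labels connect
$\{1,\dots,k\}$. On $\mathcal C_N$, select at most $k-1$ times whose coincidences
connect the walkers. At each of them, $1+V\le2\le2Rw_\pi$, where $\pi$ is the
pattern of coincidences at that time; here we use $w\ge\sigma^2\ge1/R$. Expanding the
factors at the other times, we see that $\kappa_k(N)$ is at most $C$ times the sum
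over $x_2,\dots,x_k$ of the contributions of the connected diagrams.

Given the increments, at most one choice of $(x_2,\dots,x_k)$ satisfies a connected
diagram. Summing over these points therefore gives the probability that the
constraints, viewed as equations in the starting points, have a solution. We
impose the constraints one stretch at a time. The earlier stretches divide the
walkers into components. Within each component they determine the differences of
the starting points, as functions of the increments which appear in their
constraints. Let stretch $i$ reduce the number of components by $j_i$, so that
$\sum_ij_i=k-1$.

If $j_i=0$, then (\ref{factor}) holds with the same proof. If $j_i\ge1$, then
(\ref{factor}) holds with $q(y_i)$ replaced by $N^{(j_i-1)(1+\eps)}$. This is
immediate for a simple stretch. It is also immediate if $j_i\ge2$, because
$q(v_i)\ge N^{-1-\eps}$. For a multiple stretch with $j_i=1$, one coincidence fixes
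the relative translation of the two merging components. A second coincidence then
prescribes the displacement of one walker over $(s_{i-1},t_i]$ in terms of the
other increments, and has probability at most $q(v_i)$.

Now cut the diagram before each stretch with $j_i\ge1$. Apart from the overall
factor $e^{AFN}$, the pieces whose first stretch has $j_i=j$ contribute at most
\[
N^{(j-1)(1+\eps)}\sum_{v\le N}H(v)\le CN^{j(1+\eps)},
\]
by (\ref{Hbound}). Multiplying over the pieces and summing over the compositions
of $k-1$ proves (iii).
\end{proof}

We can now fix $\eps_0$. Let $k\ge8$ be the integer of Section 1. Choose $A$ and
$\eps_1$ so that Theorem \ref{key} applies to all the orders $2,\dots,k$. Since
$R\ge1/(\Lambda\eps)$, equation (\ref{beta2}) has a root for small $\eps$, and
$\beta_2\to0$ as $\eps\to0$. We take
\begin{equation}\label{eps0}
\eps_0\le\min\big(\eps_1,\ 1/20,\ 1/(8A)\big)
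\end{equation}
so small that $\E\eta^k-1\le\eps_1$ for all $\beta\le2\beta_2$. Whenever Theorem
\ref{key} is used with $\beta>\beta_2$, it is understood that $\beta\le2\beta_2$ and
$AF\le1$.

We also record how $\kappa_j$ controls centred moments. Given $j$ paths, put
$e_i=\prod_{n\le N}\eta(n,S^i_n)$. As $\E\eta^a$ is nondecreasing in the integer
$a\ge0$,
\begin{equation}\label{centred}
\Big|\E\prod_{i=1}^j(e_i-1)\Big|\le2^j\prod_{n\le N}(1+V(\mathbf S_n)).
\end{equation}
The expectation on the left factorizes over the components of the graph of
meetings, and vanishes if some path meets no other. These facts remain true if
$\eta$ is replaced by $1$ at some times in the definition of the $e_i$.

\section{Fractional moments at the $L^2$ threshold}

In this section $\beta=\beta_2$. We first show that the disorder has an effect of
order one at every scale.

\begin{lemma}\label{lem2}
For each $K>0$ there is $c_K>0$ such that $\E\sqrt{W_{2N}(\mu)}\le1-c_K$ for all
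$N\ge1$ and all probabilities $\mu$ with $\sum_x\mu(x)|x|^{\alpha/2}\le K\sqrt N$.
\end{lemma}

\begin{proof}
Let $Y=W_N(P^N\mu)$. Averaging over the disorder up to time $N$ and using Jensen's
inequality, we get $\E\sqrt{W_{2N}(\mu)}\le\E\sqrt Y$. We have $\E Y=1$, and
$\E Y^3\le C$ by Theorem \ref{key}(i). For $a\le2N$, (\ref{tail}) shows that $P^a\mu$
gives mass at least $1/2$ to a ball of radius $C_KN^{1/\alpha}$. By the
Cauchy--Schwarz inequality, $\|P^a\mu\|_2^2\ge c_KN^{-1-\eps}$. So (\ref{var}) and
Lemma \ref{lem1}(ii) give $\Var\,Y\ge c_K$. It remains to note that
\[
(\Var\,Y)^2\le\E|Y-1|\;\E|Y-1|^3,\qquad
(\E|Y-1|)^2\le4\,\E(\sqrt Y-1)^2=8(1-\E\sqrt Y).
\]
\end{proof}

\begin{lemma}\label{lem3}
We have $\E\sqrt{W_n}\le Cn^{-c}$ for all $n\ge1$.
\end{lemma}

\begin{proof}
For $N=3^j$ and a constant $\tau>0$ to be chosen, let
\[
Y_j=\sum_xW_{0,N}(0,x)\big(1+\tau|x|^{\alpha/2}/\sqrt N\big).
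\]
Condition on the disorder up to time $N$. Put $\mu=W_{0,N}(0,\cdot)/W_N$ and
$a=\sum_x\mu(x)|x|^{\alpha/2}/\sqrt N$. Then
\[
Y_j=W_N(1+\tau a),\qquad Y_{j+1}=W_N(X+\tau X'),
\]
where $X$ has the law of $W_{2N}(\mu)$, $X'\ge0$, and $\E X'\le a/\sqrt3+C_0$ by
(\ref{tail}). Take $K=10C_0$. If $a\le K$, Lemma \ref{lem2} gives
\[
\E\sqrt{X+\tau X'}\le1-c_K+\sqrt{\tau K}\le1-c_K/2,
\]
provided that $\tau$ is small. If $a>K$, Jensen's inequality gives
\[
\E\sqrt{X+\tau X'}\le\sqrt{1+0.7\,\tau a}\le(1-c)\sqrt{1+\tau a}.
\]
Therefore $\E\sqrt{Y_{j+1}}\le(1-c)\,\E\sqrt{Y_j}$. This proves the lemma, because
$W_{3^j}\le Y_j$ and $\E\sqrt{W_n}$ is nonincreasing in $n$.
\end{proof}

\section{Proofs of Theorem \ref{thm1} and Corollary \ref{cor1}}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Theorem \ref{key}(ii) and Doob's inequality, (a) implies (e). Clearly (e)
implies (c), and (c) gives $\E W=1$, hence (b). Since $x^p\ell(x)\le C(1+x^k)$, (e)
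also implies (d), which in turn implies (b).

It remains to show that (b) fails for $\beta\ge\beta_2$. The quantity $\E\sqrt{W_n}$
is nonincreasing in $\beta$ (cf.\ \cite[Lemma 3.3]{CY}): the law of $\eta$ increases
with $\beta$ in the convex order, and $\sqrt{W_n}$ is concave in each $\eta(i,x)$. By
Lemma \ref{lem3} and Fatou's lemma, $W=0$ a.s.\ for all $\beta\ge\beta_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $M_n=Z_n/m^n$, a martingale of mean $1$. By Fatou's lemma,
$\E(\lim_nM_n|\zeta)\le W$, so the limit vanishes if $\beta\ge\beta_2$. As above, it
now suffices to prove that $\sup_n\E M_n^k<\infty$ when $\beta<\beta_2$.

A $k$-tuple of individuals of generation $n$ defines partitions $\Pi_0,\dots,\Pi_n$
of $\{1,\dots,k\}$, where $\Pi_i$ groups the individuals with the same ancestor in
generation $i$. Let $b_i$ be the number of blocks of $\Pi_i$. We bound the expected
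number of tuples with given partitions. There are at most $k-1$ steps with
$\Pi_i\ne\Pi_{i-1}$. By H\"older's inequality, each contributes a factor at most
$\E Z_1^k$, whatever the positions. Any other step contributes $m^{b_i}(1+V)$, where
$V$ is evaluated at the positions of the $b_i$ ancestors. By (\ref{replica}) and
H\"older's inequality, the product of the factors $1+V$ over a run of such steps has
expectation at most $\sup_j\E W_j^k<\infty$, from any starting positions.

The given partitions therefore contribute to $\E M_n^k$ at most
$C\prod_{i=1}^nm^{b_i-k}\le Cm^{-J}$, where $J=\#\{1\le i\le n:b_i<k\}$ and $C$ may
depend on $\beta$ and on the offspring laws. The partitions are constant after step
$J+1$, so at most $C(J+1)^{k-1}$ sequences have a given $J$. The sum over $J$
converges.
\end{proof}

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}

Both lower bounds come from one construction, in which long jumps are used to
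restart the polymer from a uniform distribution in an unexplored region. Let
$\beta\ge\beta_c$, and put
\[
L_j=\min(2^j,\lfloor1/F\rfloor),\qquad t_0=0,\qquad t_{j+1}=t_j+L_j ,
\]
with $L_j=2^j$ if $F=0$.

\begin{lemma}\label{lem4}
Almost surely, $\min\{W_n:t_{j+1}\le n\le t_{j+2}\}\ge e^{-Cj}$ for all large $j$.
\end{lemma}

\begin{proof}
Let $B\subset\Z^d$ be a cube of side $l_j=\lceil KL_j^{1/\alpha}\rceil$, where $K$ is a
large constant. For $t_{j+1}\le n\le t_{j+2}$, set
\[
X_{j,B}(n)=\frac1{L_j|B|}\sum_{a=t_j+1}^{t_{j+1}}\sum_{x\in B}
\bE\Big(\prod_{i=a}^n\eta(i,S_i)\one_{\{S_i\in B\}}\,\Big|\,S_a=x\Big).
\]
This is a nonnegative supermartingale in $n$. Let $X=X_{j,B}(t_{j+2})$. Since
$t_{j+2}-t_j\le3L_j$, (\ref{tail}) gives $\E X\ge1/2$ if $K$ is large. By
(\ref{var}), Lemma \ref{lem1}(i) and the inequality $FL_j\le1$,
\[
\E X^2\le(1+\sigma^2)\big(1+3L_j|B|^{-1}U(3L_j)\big)\le C .
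\]
Call $B$ \emph{$j$-good} if $\min_nX_{j,B}(n)\ge1/4$. By optional stopping,
$\E(X;\,B\text{ is not $j$-good})\le1/4$. Hence $\E(X;\,B\text{ is $j$-good})\ge1/4$,
and by the Cauchy--Schwarz inequality $B$ is $j$-good with probability at least
$c$. This event depends only on the disorder at the sites of $B$.

Put $B_{-1}=\{0\}$. Given $B_{j-1}$, line up adjacent disjoint cubes of side $l_j$
along the first axis, to the right of $B_{j-1}$, the first one at distance $l_j$
from $B_{j-1}$. Examine them in order. Let $B_j$ be the first $j$-good one, and $G_j$
its rank. Each cube examined is disjoint from all those examined before. So the
$G_j$ are independent geometric variables, with success probabilities at least $c$.
For $x\in B_{j-1}$ and $y\in B_j$ we have $K\le|y-x|\le CG_jl_j$, and (\ref{H1}) gives
\begin{equation}\label{jump}
\nu(y-x)\ge\frac{c\,G_j^{-d-\alpha}}{L_j|B_j|}.
\end{equation}

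For $t_{j+1}\le n\le t_{j+2}$, consider the paths which, for each $i\le j$, jump from
$B_{i-1}$ to $B_i$ at a time in $(t_i,t_{i+1}]$, and otherwise stay in their current
cube up to time $n$. Let $Y_j(n)$ be their contribution to $W_n$, and let
$Y_j=\min_nY_j(n)$. Decomposing at the jump to $B_j$ and using (\ref{jump}), we get
\[
Y_j(n)\ge c\,G_j^{-d-\alpha}\,Y_{j-1}\,X_{j,B_j}(n)\ge\tfrac c4\,G_j^{-d-\alpha}\,Y_{j-1}.
\]
This also holds for $j=0$ with $Y_{-1}=1$, since $L_0=1$. The lemma follows from the
strong law of large numbers for $(\ln G_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Here $t_j=2^j-1$, so the lower bound is Lemma \ref{lem4}. By Lemma \ref{lem3} and
the maximal inequality for the supermartingale $\sqrt{W_n}$,
\[
\P\Big(\sup_{n\ge2^j}\sqrt{W_n}>2^{-cj/2}\Big)\le C2^{-cj/2}.
\]
The Borel--Cantelli lemma gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
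By (\ref{F}), we have to show that $-\mathsf f\asymp F$. As
$t_j\sim j\lfloor1/F\rfloor$, Lemma \ref{lem4} gives $\mathsf f\ge-CF$. For the
opposite bound, let $h$ and $K$ be large constants, and put
\[
t=\lceil h/F\rceil,\qquad L=4t,\qquad M=\lceil e^{4Ah}\rceil,\qquad N=ML .
\]
Tile $\Z^d$ by cubes $I_y$, $y\in\Z^d$, of side $\lceil N^{1/\alpha}\rceil$, with
$0\in I_0$.

(i) We first show that $\sup_\mu\E W_N(\mu)^{3/4}$ can be made arbitrarily small by
the choice of $K$ and $h$, uniformly in $\beta$. The supremum is over the
probabilities $\mu$ on $I_0$. Let $B$ be the ball of $\Z^d$ with centre $0$ and radius
$KN^{1/\alpha}$, and put
\[
X_j=\sum_{x\in B}\Big(\sum_yW_{(j-1)L,jL}(x,y)-1\Big),\qquad X=\sum_{j=1}^MX_j .
\]
By (\ref{var}), $\Cov(W_L(\delta_x),W_L(\delta_y))=\sum_{a=1}^Lp_{2a}(x-y)U(L-a)$. The
sum of these covariances over $x\in\Z^d$ is
\[
\chi:=\sum_{a=1}^LU(L-a)\ge t\,U(3t)\ge ce^hL^{1+\eps},
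\]
by Lemma \ref{lem1}(ii). Under $\P$ the $X_j$ are independent and centred, with
$\E X_j^2\le|B|\chi$. So the event $\mathcal E=\{X\ge M\chi/2\}$ satisfies
$\P(\mathcal E)\le4|B|/(M\chi)$.

Consider the probability
$\Q(d\omega,dS)=\prod_{n\le N}\eta(n,S_n)\,\P(d\omega)\bP_\mu(dS)$. Its first marginal
is $W_N(\mu)\P$ and its second marginal is $\bP_\mu$. Condition under $\Q$ on the
disorder and the path up to time $(j-1)L$, and let $y=S_{(j-1)L}$. The conditional
mean of $X_j$ is
\[
m_j=\E\big(W_L(\delta_y)X_1\big)=\sum_{a=1}^L\bP(y+S_{2a}\in B)\,U(L-a)\in[0,\chi].
\]
By (\ref{centred}), its conditional second moment is
\[
\E X_1^2+\E\big((W_L(\delta_y)-1)X_1^2\big)\le|B|\chi+8\kappa_3(L),
\]
since a graph on three vertices with no isolated vertex is connected. By
(\ref{tail}), $\E_\Q(\chi-m_j)\le CK^{-\alpha}\chi$, so that
$\Q(\sum_jm_j<3M\chi/4)\le CK^{-\alpha}$. The variables $X_j-m_j$ are martingale
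differences under $\Q$. Chebyshev's inequality now gives
\[
\P(\mathcal E)+\Q(\mathcal E^c)\le
C\Big(K^{-\alpha}+\frac{|B|}{M\chi}+\frac{\kappa_3(L)}{M\chi^2}\Big).
\]
We have $|B|\le CK^d(ML)^{1+\eps}$, and $M^\eps\le2e^{h/2}$ by (\ref{eps0}). As
$FL\le4(h+1)$, Theorem \ref{key}(iii) gives $\kappa_3(L)\le CML^{2+2\eps}$. Therefore
\[
\P(\mathcal E)+\Q(\mathcal E^c)\le C\big(K^{-\alpha}+K^de^{-h/2}+e^{-2h}\big),
\]
where $C$ does not depend on $K$ or $h$. Finally, by H\"older's inequality,
$\E W_N(\mu)^{3/4}\le\P(\mathcal E)^{1/4}+\Q(\mathcal E^c)^{3/4}$. It suffices to take
$K$ large, and then $h$ large.

(ii) Let $W_N(\mu;I_y)$ be the contribution to $W_N(\mu)$ of the paths ending in
$I_y$, and let
\[
\rho=\sup_\mu\sum_y\E W_N(\mu;I_y)^{3/4}.
\]
Decompose $W_{jN}$ according to the cubes visited at the times $N,2N,\dots,jN$. By
subadditivity of $x^{3/4}$ and successive conditioning, $\E W_{jN}^{3/4}\le\rho^j$. By
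the inequalities of Jensen and H\"older and by (\ref{tail}), for $i\ge1$,
\[
\sum_{2^i\le|y|_\infty<2^{i+1}}\E W_N(\mu;I_y)^{3/4}\le C\,2^{i(d-3\alpha)/4}.
\]
Since $d<3\alpha$, there is $i_0$, independent of $N$, such that the sum over
$i\ge i_0$ is at most $1/4$. By (i), the finitely many remaining terms add up to at
most $1/4$ for suitable $K$ and $h$. Then $\rho\le1/2$, and the Borel--Cantelli lemma
yields $\mathsf f\le-c/N\le-cF$.
\end{proof}

\section{Proof of Theorem \ref{thm4}}

In this section $\beta=\beta_c$, so that $F=0$ and $U(t)\asymp t^\eps$. We identify
kernels on $\R^d$ with integral operators. Notice that
$\cW^N_{s,t}\cW^N_{t,u}=\cW^N_{s,u}$, and that
\begin{equation}\label{cell}
\langle f,\cW^N_{s,t}g\rangle
=N^{-1-\eps}\langle f^N,W_{\lfloor Ns\rfloor,\lfloor Nt\rfloor}\,g^N\rangle,
\qquad\|f^N\|_p^p\le N^{1+\eps}\|f\|_p^p,
\end{equation}
where $f^N$ is the function on $\Z^d$ given by the averages of $f$ over the cells of
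side $N^{-1/\alpha}$.

Let $\mathsf g_t$ be the density of the stable process at time $t$. The local limit
theorem \cite{Rv} states that
$\sup_x|n^{d/\alpha}p_n(x)-\mathsf g_1(n^{-1/\alpha}x)|\to0$. Let $P^N_a$ be the operator
with kernel
$N^{d/\alpha}p_a(\lfloor N^{1/\alpha}y\rfloor-\lfloor N^{1/\alpha}x\rfloor)$. By
Scheff\'e's lemma and Schur's test,
\begin{equation}\label{llt}
\|P^N_a-Q_{a/N}\|_{L^p\to L^p}\to0\qquad(N\to\infty),
\end{equation}
for each $p\ge1$, uniformly for $a/N$ in compact subsets of $(0,\infty)$.

For $0\le\delta<(t-s)/2$, let $\cW^{N,\delta}_{s,t}$ be obtained from $\cW^N_{s,t}$ by
replacing $\eta$ by $1$ at the first and the last $\lfloor N\delta\rfloor$ times. We need
two properties of these operators.

\begin{lemma}\label{lem5}
Let $K=\cW^{N,\delta}_{s,t}$, with $t-s$ bounded and $N(t-s)\ge1$.
\begin{itemize}
\item[\rm(i)] For all $f,g\in L^2\cap L^8$,
\[
\E\langle f,(K-\E K)g\rangle^4\le
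C\big((t-s)^2\|f\|_4^4\|g\|_4^4+(t-s)^3\|f\|_8^4\|g\|_8^4\big).
\]
\item[\rm(ii)] If $s$, $t$ and $\delta>0$ are fixed, then
$\Cov(\langle f,Kg\rangle,\langle\tilde f,K\tilde g\rangle)$ converges as $N\to\infty$,
uniformly for $f,g,\tilde f,\tilde g\in L^2$ in the unit ball of $L^4$, to a limit
which depends on the model only through $(Q_t)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $n\le2N(t-s)$ be the number of steps. Give a $j$-tuple of paths, with
arbitrary starting points, its probability multiplied by
$\one_{\mathcal C_n}\prod_{a\le n}(1+V(\mathbf S_a))$. This measure is translation
invariant. Under it, the starting point and the endpoint of each path have as
marginal $\kappa_j(n)$ times the counting measure. By H\"older's inequality, the
integral of $\prod_i|f^N(S^i_0)g^N(S^i_n)|$ is at most
$\kappa_j(n)\|f^N\|_{2j}^j\|g^N\|_{2j}^j$.

A graph on four vertices with no isolated vertex is connected or consists of two
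pairs. By (\ref{centred}) and (\ref{cell}), the fourth moment is thus at most
\[
CN^{-4(1+\eps)}\big(\kappa_2(n)^2\|f^N\|_4^4\|g^N\|_4^4
+\kappa_4(n)\|f^N\|_8^4\|g^N\|_8^4\big).
\]
We conclude by Theorem \ref{key}(iii) and (\ref{cell}).

(ii) Let $\cT_N$ be the measure with mass $N^{-\eps}T(u,z)$ at
$(u/N,zN^{-1/\alpha})$. Since $\sigma^{-2}=R$, for $\mathrm{Re}\,\xi>0$ and
$\theta\in\R^d$ we have
\[
\Big(\int e^{-\xi u+\mathrm i\theta\cdot z}\,\cT_N(du,dz)\Big)^{-1}
=N^\eps\sum_{a\ge1}\sum_zp_a(z)^2
\big(1-e^{-\xi a/N}\cos(N^{-1/\alpha}\theta\cdot z)\big).
\]
By (\ref{H1}), $1-\hat\nu(\theta)\le C|\theta|^\alpha$. So the inner sum is at most
$C_{\xi,\theta}\,q(a)\min(1,a/N)$ in modulus. By the local limit theorem and dominated
convergence, the right side tends to
\[
\int_0^\infty\!\!\int_{\R^d}\mathsf g_u(z)^2
\big(1-e^{-\xi u}\cos(\theta\cdot z)\big)\,dz\,du .
\]
This function of $(\xi,\theta)$ is continuous and has positive real part. By L\'evy's
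continuity theorem, the finite measures $e^{-u}\cT_N(du,dz)$ converge weakly to
$e^{-u}\cT(du,dz)$, for a measure $\cT$ determined by $(Q_t)$.

Put $l=\lfloor N\delta\rfloor$. By (\ref{cov}) and (\ref{cell}), the covariance equals
\[
N^{-1-\eps}\!\!\sum_{l<a\le b\le n-l}\sum_zT(b-a,z)\int
(P^N_af\cdot P^N_a\tilde f)(x)\,
(P^N_{n-b}g\cdot P^N_{n-b}\tilde g)(x+zN^{-1/\alpha})\,dx .
\]
The total mass $N^{-1-\eps}\sum_{a\le b}T(b-a)$ is bounded. By (\ref{llt}), we may
replace the operators $P^N$ by the stable semigroup, with an error which tends to
$0$ uniformly on the unit ball of $L^4$. The functions
\[
\Phi(a,u,z)=\int(Q_af\cdot Q_a\tilde f)(x)\,
(Q_{t-s-a-u}g\cdot Q_{t-s-a-u}\tilde g)(x+z)\,dx
\]
form a bounded equicontinuous family as long as $a$ and $t-s-a-u$ stay above
$\delta/2$, because $(a,z)\mapsto\mathsf g_a(\cdot+z)$ is continuous in $L^1$. Weak
convergence is uniform over such families. Hence the covariance converges
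uniformly to
\begin{equation}\label{limcov}
\int\one_{\{\delta\le a\le t-s-u-\delta\}}\,\Phi(a,u,z)\,da\,\cT(du,dz),
\end{equation}
the boundary of the domain being negligible because of the factor $da$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Consider two independent models satisfying the assumptions, with the same
semigroup $(Q_t)$, each at its own critical point. They may be two copies of one
model. Objects attached to the second model carry a prime. Fix finitely many
intervals $[s_i,t_i]$ and real functions $\varphi_i,\psi_i\in C_c(\R^d)$, and put
\[
X=\sum_i\langle\varphi_i,\cW^N_{s_i,t_i}\psi_i\rangle .
\]
Define $X'$ in the same way from the second model at scale $N'$. We shall prove that
\begin{equation}\label{cauchy}
\E e^{\mathrm iX}-\E e^{\mathrm iX'}\to0\qquad(N,N'\to\infty).
\end{equation}
Constants may now depend on the intervals and on the test functions.

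For large $M$, divide $[0,\max_it_i]$ into $J\le CM$ slices with lengths in
$[1/(2M),1/M]$, so that all the $s_i$ and $t_i$ are endpoints of slices. Let $K_j$ be
the operator $\cW^{N,\delta}$ of the $j$th slice, with $\delta=M^{-2}$. Let $\tilde X$
be obtained from $X$ by replacing each $\cW^N_{s_i,t_i}$ by the corresponding product
of the $K_j$. We take $N$ and $N'$ large compared with $M^2$.

(i) We first compare $X$ with $\tilde X$. Put $l=\lfloor N\delta\rfloor$. The disorder
has been removed on $2J$ intervals of $l$ integers. By the orthogonal expansion
behind (\ref{cov}), and by (\ref{cell}), $\E(X-\tilde X)^2$ is at most $CN^{-1-\eps}$
times the total weight of the chains in $[1,CN]$ which meet one of these intervals.

Let $I$ be one of the intervals. Let $\Sigma$ be the total weight of the chains of
positive integers whose last point is their only point in $I$. Prolonging such
chains for a time at most $l$ produces distinct chains, which end in an interval of
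$2l$ integers. Hence $\Sigma\,\sigma^{-2}U(l)\le2l\,U(CN)$. Cutting at the first point
in $I$, we see that the chains meeting $I$ have weight at most
\[
\Sigma\,\sigma^{-2}U(CN)\le\frac{2l\,U(CN)^2}{U(l)}\le Cl^{1-\eps}N^{2\eps}.
\]
Therefore
\begin{equation}\label{gaps}
\E(X-\tilde X)^2\le CM(l/N)^{1-\eps}\le CM^{-1+2\eps},
\end{equation}
and similarly for $X'$.

(ii) We next pass from $\tilde X'$ to $\tilde X$ one slice at a time. Let $X^{(j)}$
be formed with the operators $K_1,\dots,K_j,K'_{j+1},\dots,K'_J$. Then
$X^{(0)}=\tilde X'$, $X^{(J)}=\tilde X$, and
\[
X^{(j)}=Y+\sum_i\langle f_i,K_jg_i\rangle,\qquad
X^{(j-1)}=Y+\sum_i\langle f_i,K'_jg_i\rangle .
\]
The sums run over the $i$ such that $[s_i,t_i]$ contains slice $j$. The function $f_i$
is $\varphi_i$ carried forward by unprimed operators, and $g_i$ is $\psi_i$ carried
backward by primed ones. Thus $f_i$ and $g_i$ are independent, and $(Y,(f_i),(g_i))$
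is independent of $(K_j,K'_j)$. We claim that
\begin{equation}\label{norms}
\E\|f_i\|_p^p+\E\|g_i\|_p^p\le CM^{2(\eps+\gamma)}\qquad(p=2,4,8).
\end{equation}
Indeed, let $G$ be a nonnegative random kernel on $\Z^d$ with translation invariant
law. By H\"older's inequality,
$|G\psi(x)|^p\le(\sum_yG(x,y))^{p-1}\sum_yG(x,y)|\psi(y)|^p$. Taking expectations and
summing over $x$,
\[
\E\|G\psi\|_p^p\le\|\psi\|_p^p\;\E\Big(\sum_yG(0,y)\Big)^p .
\]
Apply this to the lattice kernel of a non-empty product of consecutive $K_j$, or to
its transpose. The disorder has been removed at both ends and the walk is
symmetric. So $\sum_yG(0,y)$ is a conditional expectation of a copy of
$W_n(P^{l-1}\delta_0)$, with $n\le CN$. Theorem \ref{key}(i) bounds its $p$th moment by
$C(N/l)^{\eps+\gamma}$. The same applies to the second model, and (\ref{norms})
follows.

Let $\Delta=\sum_i\langle f_i,(K_j-\E K_j)g_i\rangle$, and define $\Delta'$ likewise with
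$K'_j$. By Lemma \ref{lem5}(i) and (\ref{norms}),
$\E\Delta^4\le CM^{-2+4(\eps+\gamma)}$. Since $\eps+\gamma\le3/20$, we get
\[
\E|\Delta|^3+\E|\Delta'|^3\le CM^{-21/20}.
\]
Let $v$ and $v'$ be the variances of $\Delta$ and $\Delta'$ given $(Y,(f_i),(g_i))$. A
Taylor expansion under this conditioning yields
\[
\big|\E e^{\mathrm iX^{(j)}}-\E e^{\mathrm iX^{(j-1)}}\big|
\le\sum_i\E\big|\langle f_i,(\E K_j-\E K'_j)g_i\rangle\big|
+\tfrac12\E|v-v'|+CM^{-21/20}.
\]
Fix $M$ and let $N,N'\to\infty$. The first term on the right tends to $0$ by
(\ref{llt}) and (\ref{norms}). By Lemma \ref{lem5}(ii),
$|v-v'|\le o(1)\sum_i\|f_i\|_4^2\|g_i\|_4^2$ with a deterministic $o(1)$, so the second
term also tends to $0$. Summing over $j$ and using (\ref{gaps}), we obtain
\[
\limsup_{N,N'\to\infty}\big|\E e^{\mathrm iX}-\E e^{\mathrm iX'}\big|
\le C\big(M^{-1/20}+M^{-1/2+\eps}\big).
\]
Letting $M\to\infty$ proves (\ref{cauchy}).

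(iii) The measures $\cW^N_{s,t}$ are tight for the vague topology, since their
means are locally bounded. Finite sums of the form $X$ determine the
finite-dimensional laws of any limit. Hence (\ref{cauchy}) gives both the
convergence and assertion (i) of the theorem. Assertion (ii) follows from the exact
identity
\[
a^{-d/\alpha}\,\cW^N_{as,at}(a^{1/\alpha}\,\cdot\,)=\cW^{aN}_{s,t}(\cdot).
\]

Finally, let $\varphi,\psi\in C_c(\R^d)$ be nonnegative and not identically zero. By
Lemma \ref{lem5}(i) with $\delta=0$, the variables
$\langle\varphi,\cW^N_{s,t}\psi\rangle$ are bounded in $L^4$. So their means and
variances converge to those of the limit. The mean is given by (\ref{llt}). The
variance is at least that of the conditional expectation
$\langle\varphi,\cW^{N,\delta}_{s,t}\psi\rangle$, where $\delta=(t-s)/4$, and the latter
converges to (\ref{limcov}). There $\Phi>0$, because symmetric stable densities are
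positive. Moreover $\cT([0,u]\times\R^d)\ge cu^\eps$ for all $u>0$, by Lemma
\ref{lem1}(ii). The limit therefore has positive variance, which proves assertion
(iii).
\end{proof}

\end{document}
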